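# Approximation Schemes for Offline and Online List Update

Claude

*Autonomous unpublished manuscript*

## Abstract

We address two long-standing questions about **List Update**. The best randomized competitive ratio has been known since 1995 to lie between 1.5 and 1.6. The offline problem has been known since 2000 to be NP-hard, and its best published approximation ratio is 1.6.

We show that, up to a factor of $1+\varepsilon$, both problems reduce to lists whose length depends only on $\varepsilon$. For the **offline** problem this gives an efficient polynomial-time approximation scheme. For the **online** problem it gives a randomized algorithm whose competitive ratio is within $\varepsilon$ of the best possible, and it shows that the optimal ratio can be computed to any precision. The results hold both with and without free exchanges.

In contrast, offline **List Update with Time Windows** is at least as hard to approximate as precedence-constrained single-machine scheduling.

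## 1 Introduction

In **List Update**, an algorithm keeps $n$ items in a list and receives requests for them. A request costs the position of its item, and swapping two adjacent items costs 1. In the *standard model* the requested item may also be moved forward for free. In the *paid-exchange model* it may not.

The problem is one of the origins of competitive analysis, yet its randomized competitive ratio is unknown in both models. For any fixed list length, the ratio can be approximated by solving a finite game. This says little about the supremum over all lengths, because a long list has many scales. One input may cycle quickly through ten items, more slowly through a thousand, and rarely through a million, with all three scales costing the same. Such inputs might be harder than any input on a short list.

The offline problem meets a similar obstacle. Dynamic programming handles short lists. For long lists, the known approximation algorithms are built from online rules and lose a constant factor.

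We remove both obstacles by reducing long lists to short ones.

### 1.1 Our Results

Let $m$ be the number of requests. Let $c_n$ be the optimal randomized competitive ratio for $n$ items against an oblivious adversary, and let $c^*=\sup_n c_n$. The offline optimum $OPT$ is the same in the two models.

**Theorem 1.1.** For every $\varepsilon>0$, a deterministic algorithm computes a solution of cost at most $(1+\varepsilon)\,OPT$ in time $f(\varepsilon)\cdot\mathrm{poly}(n,m)$.

The problem is NP-hard [4] and $OPT$ is an integer of size at most $nm$. Hence there is no fully polynomial scheme unless P = NP, and Theorem 1.1 settles the approximability of the problem.

**Theorem 1.2.** Fix either model. Given $\varepsilon>0$, one can compute an integer $N\le 2^{2^{O(1/\varepsilon^2)}}$ and a rational number $\gamma$ such that
$$\gamma\le c_N\le c^*\le\gamma+\varepsilon .$$
One can also construct a randomized online algorithm that is $(\gamma+\varepsilon)$-competitive for every list length and uses $f(\varepsilon)\cdot\mathrm{poly}(n)$ time per request.

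Thus every competitive ratio achieved by any algorithm, efficient or not, is matched up to $\varepsilon$ by an efficient one. The theorem does not give a closed form for $c^*$, and the computation is far too large to carry out.

Our last result concerns the time-window model of Azar, Lewkowicz and Vainstein [9]. There, each request must be served within a given interval, and one access serves all pending requests in a prefix of the list.

**Theorem 1.3.** For every $\varepsilon>0$, a polynomial-time $\alpha$-approximation for offline List Update with Time Windows yields a polynomial-time $(1+\varepsilon)\alpha$-approximation for Minimum Latency Set Cover.

Minimum Latency Set Cover [15] has the same approximability threshold as the scheduling problem $1|\mathrm{prec}|\sum w_jC_j$ [24]. That problem has no approximation scheme unless SAT has randomized subexponential-time algorithms [7]. It has no $(2-\varepsilon)$-approximation under the variant of the Unique Games Conjecture used in [10]. Both statements therefore carry over to time windows.

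### 1.2 Previous Work

Sleator and Tarjan [22] proved that Move-to-Front ($MTF$) is 2-competitive in the standard model. Reingold, Westbrook and Sleator [21] gave randomized counter algorithms with smaller ratios. The best published bounds are $1.6$, by Albers, von Stengel and Werchner [3], and $1.5$, by Teia [23]. Ambühl, Gärtner and von Stengel proved a lower bound of $1.50084$ when accesses cost one unit less [5]. They also showed that $1.6$ is optimal among projective algorithms [6]. With paid exchanges, the randomized ratio lies between $1.5$ and $2.64$ [2, 21], and the deterministic ratio lies between $3$ and $3.3904$ [21, 11].

Offline, Reingold and Westbrook [20] gave an exact exponential-time algorithm and Ambühl [4] proved NP-hardness. The best approximation ratio we know of in the literature is that of [3]. Boyar et al. [13] obtained a deterministic constant-factor approximation from online rules.

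Azar, Lewkowicz and Vainstein [9] gave constant-competitive algorithms for time windows and delays. Variants without prefix service are studied in [1, 18].

Günther, Maurer, Megow and Wiese [14] introduced schemes that approximate the optimal competitive ratio, for scheduling problems. Mömke [19] gave one for $k$-server in a fixed finite metric. Our Lemma 5.2 follows his restart and linear-programming approach. The new difficulty is to make the finite game independent of $n$.

We also borrow shifting [16], random counters [21], and caches of geometrically growing sizes [12]. Additive approximation of dense ordering problems appears in [8], and it is turned into a multiplicative guarantee for tournaments in [17].

### 1.3 Our Techniques

**Separating scales.** We use the list of $MTF$ to split the input into subinstances, one for each range of positions. Every item receives a level, and the subinstance of a level dictates the order inside that level. An item moves to a lower level only after a random number of closely spaced requests, so these moves are cheap compared with the accesses. A random choice of ranges makes the remaining interaction between levels negligible. It then suffices to solve each subinstance with an error per request that is a small fraction of its list length.

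**The offline problem.** With this error allowed, a stretch of $O(n)$ requests can be served by a constant number of lists. Items then fall into a constant number of types, and we search over orderings of groups of items.

**The online problem.** Here types are not known in advance. We run an optimal algorithm on a short list of virtual items, and each real item follows a random virtual mentor. A tree records the request histories of the real items. Virtual requests are issued ahead of time in random batches, independently of the coins of the short-list algorithm. A potential function shows that the real list pays, up to the allowed error, only the scaled cost of the virtual list.

## 2 The Model

For a list $\pi$, let $\pi(x)$ be the position of item $x$. Let $d(\pi,\pi')$ be the number of pairs that $\pi$ and $\pi'$ order differently. This is the number of swaps needed to pass between them, and it is less than $n^2/2$.

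The initial list is given. A request to $x$ costs $\pi(x)$. In the standard model, $x$ may then be moved forward for free. Paid swaps are allowed before the first request and after each request. An algorithm is $c$-competitive if $\mathbb E[ALG(\sigma)]\le c\cdot OPT(\sigma)+\alpha$ for all $\sigma$, where $\alpha$ may depend on $n$ but not on $\sigma$. The ratio $c_n$ is the infimum of such $c$. All $O(\cdot)$ terms hide absolute constants.

We use the following standard facts.

- A free move can be replaced by paid swaps just before the access, at the same total cost. We therefore take optimal solutions to use paid swaps only. They can be computed in time $(n!)^{O(1)}m$.
- Appending items that are never requested does not change $OPT$, and deleting them from a solution does not increase its cost. We call this *padding*. It shows that $c_n$ is nondecreasing.
- The total access cost of $MTF$ is at most $2\,OPT$ [22]. Hence $c^*\le4$ in both models.

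To *truncate a sequence at $M$* is to keep only the first $M$ requests to each item. This does not increase $OPT$.

**Lemma 2.1.** Let $\sigma$ have at most $T$ requests. A solution for its truncation at $M$ can be converted online into a solution for $\sigma$ at extra cost at most $(nT+T^2)/M$.

*Proof.* After the $M$-th request to an item, move it into a front zone and leave it there. Order the other items as in the given solution. At most $T/M$ items are moved, each at cost at most $n$. Every request costs at most $T/M$ extra. ∎

## 3 The Algorithm for Separating Scales

Fix an integer $C\ge2$ and put $H=2^{C^2}$. The algorithm has two parameters, $a\in\{0,\dots,C^2-1\}$ and $R\in\{1,\dots,C\}$. Let $b_i=2^aH^i$ for $i\ge 0$, and $b_{-1}=0$. Let $h$ be the least index $i\ge0$ with $b_i\ge n$, and pad the list to $b_h$ items. We simulate $MTF$ on the input $\sigma$.

**Definition 3.1.** *Cache $i$* consists of the first $b_i$ items in the list of $MTF$. A request to an item outside it is an *$i$-miss*, and it evicts one item from the cache. The cache has $b_i$ *slots*, initially filled in list order. An entering item takes the slot of the evicted item.

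The *$i$-age* of an item in cache $i$ is the number of requests to it since its latest $i$-miss, including that miss. It is $\infty$ if the item has had no $i$-miss. The $i$-age of a request is the $i$-age of its item just after the request.

**Definition 3.2.** The sequence $\sigma^0$ contains all requests. For $1\le i\le h$, the sequence $\sigma^i$ contains the requests whose $(i-1)$-age is at most $C$. We view $\sigma^i$ as an instance on the $b_i$ slots of cache $i$, where each request names the slot that its item occupies just after the request. Put
$$m_i=|\sigma^i|,\qquad m_{h+1}=0,\qquad \Gamma=\sum_{i=1}^h b_{i-1}m_i .$$

These instances are generated online and do not depend on $R$.

**Definition 3.3.** The *level* of an item is the least $i$ such that the item is in cache $i$ and has $i$-age at least $R$. An increase of level is a *demotion*, and a decrease is a *promotion*.

Every item has a level, since all $h$-ages are infinite. Let $A_i$ be an algorithm for $\sigma^i$.

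**Algorithm 1.** Keep the list sorted by level. Inside level $i$, order the items as $A_i$ orders their slots. **Upon** a request to $x$:

1. Access $x$, and pass the request to every $A_i$ whose instance contains it. If $x$ has level $i$ and $A_i$ makes a free move, copy that move inside level $i$.
2. Update the levels, moving each affected item to its new place. Perform the demotions first, from the highest level down, and then the promotion, if any.
3. Let the $A_i$ make their paid swaps. Copy each swap of $A_i$ that exchanges two items of level $i$.

Swaps made before the first request are copied as in step 3. We prove the following theorem in Appendix A.

**Theorem 3.4.** Let $a$ and $R$ be uniformly random, and let the $A_i$ be independent of $R$. For every $\sigma$:

1. For each $a$ and each run of the $A_i$, the expected cost of Algorithm 1 is at most $(1+2/C)\sum_iA_i(\sigma^i)+O(\Gamma)$.
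2. For each $a$, we have $\sum_iOPT(\sigma^i)\le(1+2/C)\,OPT(\sigma)+O(\Gamma)$.
3. $\mathbb E_a[\Gamma]\le4\,OPT(\sigma)/C$.

For $i\geq1$ we have $b_im_i/H=b_{i-1}m_i$. We can therefore afford an additive error of $O(b_im_i/H)$ on $\sigma^i$. The next two sections achieve this.

## 4 The Algorithm for the Offline Problem

Let $n$ and $H\ge2$ be powers of two. In this section put $J=H^7$ and $M=H^4$, and let $Q$ be the least power of two that is at least $H^8(M+1)^J$.

**Algorithm 2.** If $n<Q$, solve the instance exactly. Otherwise, if $m\le n/H$, use $MTF$, with its free moves replaced by paid swaps as in Section 2. In the remaining case, cut the input into *segments* of $Hn$ requests, the last possibly shorter. Return to the initial list between segments. **For each** segment:

1. Truncate it at $M$ and cut it into $J$ *blocks* of at most $Hn/J$ requests.
2. Divide the initial list into $H^2$ equal intervals. The *type* of an item is its interval, followed by its number of requests in each block.
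3. Sort the items lexicographically by type, and cut this order into $Q$ *groups* of size $g=n/Q$.
4. Consider all solutions that use one list per block, with every group contiguous and in a fixed internal order. Choose the cheapest and apply Lemma 2.1.

We prove the following theorem, and deduce Theorem 1.1, in Appendix B.

**Theorem 4.1.** Algorithm 2 has cost at most $OPT+O(nm/H)$. It runs in time $2^{2^{\mathrm{poly}(H)}}\mathrm{poly}(n,m)$.

## 5 The Algorithm for the Online Problem

Let $H\ge2$ be a power of two. In this section put
$$M=H^2,\qquad F=H^5,\qquad N=F^2(F+3)^M .$$
Let $B$ be an online algorithm for $N$ *virtual* items. We use it to serve $n>N$ *real* items, where $n$ is a power of two. The number $g=n/F^{M+2}$ is then an integer.

We cut the input into segments of $Hn$ requests. Each segment is truncated at $M$, using Lemma 2.1, and is served by a fresh run of the following procedure.

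**The tree.** Take a complete $F$-ary tree of depth $M$. A node at depth $i$ has capacity $n_i=n/F^i$. When it is *opened*, it receives $N_i=F^2(F+3)^{M-i}$ virtual items. Its *pool* $P_u$ consists of those that it has not passed to a child.

Real items start at the root and descend one edge with each request. Let $r_u$ be the number of real items currently at $u$. The *vacancy* $z_u$ is the capacity of $u$ minus the number of real items that have ever entered $u$. The root starts open, holds all virtual items, and has vacancy 0.

**Mentors.** Every real item has a *mentor* in the pool of its node. The real list is kept sorted by $B$'s order of the mentors, with ties broken by a fixed order.

To *redraw* a mentor from a set $S$ into a set $S'$, order both sets as in $B$'s current list. If the mentor is the $k$-th item of $S$, choose $\xi$ uniformly in $((k-1)/|S|,\,k/|S|]$. The new mentor is the $\lceil\xi|S'|\rceil$-th item of $S'$. A uniform mentor in $S$ becomes a uniform mentor in $S'$.

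**Algorithm 3.**

**Initialization:** Choose independent uniform mentors, sort the real list, and call Open(root).

**Open($u$)**, for $u$ at depth $i$:

1. Open the next child $u'$ of $u$. Transfer a uniformly random set of $N_{i+1}$ items from $P_u$ to $P_{u'}$. One at a time, redraw the mentors of the real items at $u$ from the old pool of $u$ into its new pool.
2. Request the items of $P_{u'}$ from $B$, once each, in uniformly random order.
3. If $u'$ is not a leaf, call Open($u'$).

**Upon** a request to a real item $x$ at node $u$:

1. Access $x$. Let $u'$ be the opened child of $u$ with positive vacancy.
2. Let $x$ enter $u'$, and redraw its mentor from $P_u$ into $P_{u'}$. Move $x$ accordingly, for free if the model allows it.
3. If now $z_{u'}=0$ and $u$ has an unopened child, call Open($u$).

The node $u$ is not a leaf, because the segment is truncated. The child $u'$ exists, because at most $n_i=Fn_{i+1}$ items enter a node at depth $i$ and $x$ has not yet left $u$.

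**Theorem 5.1.** Suppose that $\mathbb E[B(\tau)]\le c\cdot OPT(\tau)+O(N^2)$ for all $\tau$, where $c=O(1)$. Then the expected cost of Algorithm 3 is at most $c\cdot OPT+O(nm/H+n^2)$.

The algorithm $B$ comes from a finite game.

**Lemma 5.2.** Let $\gamma$ be the least $c\ge1$ for which some randomized algorithm on $N$ items has expected cost at most $c\cdot OPT+4N^2$ on every sequence of at most $CN^2$ requests. Then $\gamma$ is a computable rational number and $\gamma\le c_N$. Moreover, one can construct an algorithm $B$ such that, for all $\tau$,
$$\mathbb E[B(\tau)]\le(\gamma+O(1/C))\,OPT(\tau)+O(N^2).$$

We prove both statements, and deduce Theorem 1.2, in Appendix C.

## 6 Potential Functions for the Two Reductions

### 6.1 Separating Scales

A demoted item must be inserted at its proper place in its new level, and this place may be far back. We save for the insertion in advance. Fix $i$. Let $\rho$ be either the list of $A_i$ or the list of an optimal solution for $\sigma$. In the first case, an item is identified with its slot as long as its level is at most $i$.

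**Definition 6.1.** $\Psi_i$ is the number of pairs $(x,y)$ such that $x$ has level less than $i$, $y$ has level $i$, and $y$ precedes $x$ in $\rho$.

### 6.2 Following a Short List

For a virtual item $v\in P_u$, define its *load* as $\ell(v)=r_u/|P_u|$. For a set $S$ of virtual items, let $G_S(v)$ be the fraction of $S$ that lies strictly behind $v$ in $B$'s list. Write $G_u$ for $G_{P_u}$. Put $\theta(s)=s^+=\max(s,0)$ in the standard model, and $\theta(s)=|s|$ in the paid-exchange model.

Each opened non-root node $u$ has a *prepaid vacancy* $\bar z_u\le z_u$. If $u$ has depth $i$, then $\bar z_u$ starts at 0 and grows by $n_i/N_i$ just before each virtual request made in the opening of $u$. After these requests it equals $z_u$, and the two remain equal.

**Definition 6.2.** With $p(u)$ denoting the parent of $u$, and $u$ ranging over the opened non-root nodes, let
$$\Phi=\sum_u\sum_v\ell(v)\Big[\bar z_u\,G_{p(u)}(v)+z_u\,\theta\big(G_u(v)-G_{p(u)}(v)\big)\Big].$$

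The first term pays for accessing the real items that will enter $u$. The second pays for moving them to their new mentors.

## 7 Conclusion and Open Problems

We have reduced List Update, up to a factor of $1+\varepsilon$, to lists of constant length.

- The offline problem has an efficient polynomial-time approximation scheme.
- The optimal randomized competitive ratio is computable, and efficient algorithms approach it.
- Open problems: The numerical value of $c^*$ remains unknown, and a much smaller bound on $N$ could help to find it. Our online reduction needs a random shift, so it does not cover deterministic algorithms with paid exchanges. It is also open whether the optimal competitive ratios for time windows and delays are determined by short lists.

## Appendix A. The Analysis for Separating Scales

**Observation A.1.**

1. At most $b_i$ items have level at most $i$.
2. Every request of $\sigma^{i+1}$ belongs to $\sigma^i$. A request to an item of level $i$ belongs to $\sigma^i$.
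3. A demotion raises the level by one, and there are at most $m_i$ demotions into level $i$.
4. Only the requested item can be promoted. It is promoted out of level $i$ only if the $(i-1)$-age of the request equals $R$.

*Proof.* The caches are nested. Every $(i+1)$-miss is an $i$-miss, so the $(i+1)$-age of an item in cache $i$ is at least its $i$-age. This gives part 1 and the first claim of part 2.

An item of level $i\ge1$ is either outside cache $i-1$ or has $(i-1)$-age less than $R$. A request to it therefore has $(i-1)$-age at most $R\le C$. It is promoted only if this age reaches $R$. The ages of other items do not change. This proves parts 2 and 4.

An item of level $i-1$ is demoted only when it is evicted from cache $i-1$. It then remains in cache $i$, with $i$-age at least $R$. The miss that evicts it has $(i-1)$-age 1 and so belongs to $\sigma^i$. ∎

Fix $i$ and $\rho$ as in Section 6.1. In both cases, levels are updated after the access and any free move, and before the following paid swaps. The *rank* of an item is the number of level-$i$ items that precede it in $\rho$. We define three quantities.

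- $X_i$ is the number of paid swaps in $\rho$ between two level-$i$ items, plus the sum of the ranks of items at their demotions into level $i$.
- $Y_i$ is the number of paid swaps in $\rho$ between two items whose larger level is $i$.
- $Z_i$ is the sum of the ranks of items at their promotions out of level $i$.

**Lemma A.2.** $X_i\le Y_i+Z_i+O(b_{i-1}m_i+b_im_{i+1})$.

*Proof.* The potential $\Psi_i$ starts at 0 and is nonnegative. We bound the increase of $X_i+\Psi_i$ in each event.

- A paid swap increases it by at most 1, and only if the swap is counted in $Y_i$.
- A free move of $A_i$ increases it by at most $b_{i-1}$. There are at most $m_i$ such moves.
- A demotion into level $i$ removes from $\Psi_i$ exactly the rank that it adds to $X_i$. It creates at most $b_{i-1}$ new pairs. There are at most $m_i$ such demotions.
- A promotion out of level $i$ creates as many pairs as it adds to $Z_i$.
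- A promotion from a level above $i$ to a level at most $i$ creates at most $b_i$ pairs. Its request belongs to $\sigma^{i+1}$.

No other event increases $X_i+\Psi_i$. ∎

*Proof of Theorem 3.4, part 1.* For each $i$, let $\rho$ be the list of $A_i$. An access to a level-$i$ item costs at most $b_{i-1}$ more than the corresponding access of $A_i$. A demotion into level $i$, or a promotion out of it, costs at most $b_{i-1}$ plus the rank of the item. Each of these events occurs at most $m_i$ times.

Let $\mathrm{acc}(A_i)$ be the access cost of $A_i$. By Lemma A.2, the total cost is at most
$$\sum_i\big(\mathrm{acc}(A_i)+X_i+Z_i\big)+O(\Gamma)\le\sum_i\big(A_i(\sigma^i)+2Z_i\big)+O(\Gamma).$$
A given request of $\sigma^i$ causes a promotion out of level $i$ for at most one value of $R$. The rank is then at most the cost of that access in $A_i$. Hence $\mathbb E_R[Z_i]\le\mathrm{acc}(A_i)/C$. ∎

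*Proof of part 2.* Let $\rho$ be the list of an optimal solution for $\sigma$. For each $R$, we build a solution for $\sigma^i$ with three zones. The first holds the slots of the items of level less than $i$. The second holds the slots of the level-$i$ items, in the order of $\rho$. The third holds the remaining slots. We make no swaps merely to reorder the first or third zone. A slot promoted out of the second zone goes to the end of the first.

Following the swaps of $\rho$, the demotions into level $i$, and the promotions out of it costs at most $X_i+Z_i+b_{i-1}m_i$. A slot enters or leaves the third zone at most $2m_{i+1}$ times, at cost at most $b_i$ each time.

Now consider a request of $\sigma^i$.

- If its item has level less than $i$, it costs at most $b_{i-1}$.
- If its item has level $i$, it costs at most $b_{i-1}$ plus its cost in $\rho$.
- Otherwise it costs at most $b_i$ and belongs to $\sigma^{i+1}$.

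Each request has one level, and each swap of $\rho$ is counted in one $Y_i$. Lemma A.2 therefore gives
$$\sum_iOPT(\sigma^i)\le OPT(\sigma)+2\sum_iZ_i+O(\Gamma).$$
Let $p_t$ be the cost of request $t$ in $\rho$. As in part 1,
$$\mathbb E_R\sum_iZ_i\le\frac1C\sum_t\ \sum_{i:\,t\in\sigma^i}\min(p_t,b_i)\le\frac{OPT(\sigma)+\Gamma}{C}.$$
For the last step, bound the term with the largest $i$ by $p_t$. Bound every other term by $b_i$, and note that then $t\in\sigma^{i+1}$. Averaging over $R$ proves the claim. ∎

*Proof of part 3.* Let $s_t$ be the cost of request $t$ for $MTF$. Each $i$-miss accounts for at most $C$ requests of $\sigma^{i+1}$, so $m_{i+1}\le C\,|\{t:s_t>b_i\}|$. Each power of two has the form $2^aH^i$ for exactly one $a$. Hence
$$\mathbb E_a[\Gamma]\le\frac{C}{C^2}\sum_t\sum_{j\ge0:\,2^j<s_t}2^j\le\frac2C\sum_ts_t\le\frac4C\,OPT(\sigma).\qquad∎$$

## Appendix B. The Analysis for the Offline Algorithm

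The first lemma replaces a stretch of a solution by a single list.

**Lemma B.1.** Suppose that $D$ swaps lead from $\pi$ to $\pi'$. Let $\lambda$ order the items by the smallest position they hold along the way, with ties broken arbitrarily. Then $d(\pi,\lambda)+d(\lambda,\pi')\le D$. Moreover, $\lambda(x)\le p+\sqrt{2D}$ for every position $p$ that $x$ holds along the way.

*Proof.* If $x$ precedes $y$ throughout, its smallest position is strictly smaller than that of $y$. Thus a pair that is never swapped contributes 0 to $d(\pi,\lambda)+d(\lambda,\pi')$. A pair swapped once contributes 1, and any other pair contributes at most 2. This proves the first claim.

Suppose that $s$ items start behind position $p$ and reach the first $p$ positions. Then $\lambda(x)\le p+s$. These items need at least $1+\dots+s$ forward steps, and each swap provides one. Hence $s\le\sqrt{2D}$. ∎

**Corollary B.2.** Let $\sigma$ consist of $J$ blocks of at most $Hn/J$ requests, and let $\lambda_0$ be the initial list. There are lists $\lambda_1,\dots,\lambda_J$ such that serving block $j$ with $\lambda_j$ costs, including all swaps, at most $OPT(\sigma)+n^2\sqrt{2H^3/J}$.

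*Proof.* Apply Lemma B.1 to the part of an optimal solution that serves each block. By the triangle inequality, the swap cost does not increase. The swap counts satisfy $\sum_jD_j\le OPT(\sigma)\le Hn^2$. The access cost increases by at most
$$\frac{Hn}J\sum_j\sqrt{2D_j}\le\frac{Hn}J\sqrt{2JHn^2}.\qquad∎$$

**Lemma B.3.** Partition the items into groups of size $g$, and choose an independent uniform representative of each group. For a list $\lambda$, let $\tilde\lambda$ order the groups as $\lambda$ orders their representatives. For all lists $\lambda,\lambda'$ and every group $\mathcal G$,
$$g^2\,\mathbb E[d(\tilde\lambda,\tilde\lambda')]\le d(\lambda,\lambda'),\qquad g^2\,\mathbb E[\tilde\lambda(\mathcal G)]\le g^2+\sum_{x\in\mathcal G}\lambda(x).$$

*Proof.* Two items in different groups are both representatives with probability $1/g^2$. For the first bound, sum over the pairs that $\lambda$ and $\lambda'$ order differently. For the second, sum over the pairs $(x,y)$ with $x\in\mathcal G$, $y\notin\mathcal G$, and $y$ before $x$. ∎

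*Proof of Theorem 4.1.* Suppose first that $m\le n/H$. For a requested item $x$, let $k_x$ count the never-requested items that initially precede it. Then $MTF$ pays at most $\sum_xk_x+m^2$. Every solution pays at least $\sum_xk_x$, since each such pair is either swapped or contributes to an access. The error is at most $m^2\le nm/H$.

Next consider one truncated segment. Take the lists of Corollary B.2, whose error is $O(n^2/H^2)$. Apply Lemma B.3, and expand each $\tilde\lambda_j$ into a list $\hat\lambda_j$ by writing out the groups. The lists $\hat\lambda_1,\dots,\hat\lambda_J$ form a candidate in step 4. We bound its expected cost.

*Swaps.* We have $\mathbb E[d(\hat\lambda_{j-1},\hat\lambda_j)]=g^2\,\mathbb E[d(\tilde\lambda_{j-1},\tilde\lambda_j)]\le d(\lambda_{j-1},\lambda_j)$. Every group lies inside one interval of the initial list, so $d(\lambda_0,\hat\lambda_0)\le n^2/H^2$.

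*Groups with several types.* There are at most $H^2(M+1)^J$ types, and hence at most that many such groups. They contain at most $n/(H^2M)$ items. The requests to these items cost at most $n^2/H^2$.

*Groups with one type.* Suppose that each item of $\mathcal G$ has $w$ requests in block $j$. These requests cost at most $wg^2\tilde\lambda_j(\mathcal G)$. In expectation this is at most $wg^2+w\sum_{x\in\mathcal G}\lambda_j(x)$. The terms $wg^2$ sum to at most $g\cdot Hn\le n^2/H^2$.

Lemma 2.1 adds $O(n^2/H^2)$. Thus each segment is solved with error $O(n^2/H^2)$.

There are at most $m/(Hn)$ boundaries between segments. Returning to the initial list at a boundary adds at most $n^2$ to our cost or to that of an optimal solution. Since $n<Hm$, the total error is
$$O\Big(\frac{n^2}{H^2}\Big(\frac m{Hn}+1\Big)+\frac{nm}H\Big)=O\Big(\frac{nm}H\Big).$$
Step 4 examines $(Q!)^J$ candidates, which gives the running time. ∎

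*Proof of Theorem 1.1.* For each $a$, solve every $\sigma^i$ by Algorithm 2. The instance $\sigma^0$ is solved exactly, because $b_0<H<Q$. Therefore
$$\sum_iA_i(\sigma^i)\le\sum_iOPT(\sigma^i)+O(\Gamma).$$
Run Algorithm 1 for every pair $(a,R)$ and keep the best solution. By Theorem 3.4, the average cost is at most $(1+O(1/C))\,OPT(\sigma)$. Take $C=\Theta(1/\varepsilon)$. All the lists have at most $Hn$ items, so the running time is as claimed. ∎

## Appendix C. The Analysis for the Online Algorithm

Fix a truncated segment $\sigma$, and let $\tau$ be the sequence of virtual requests. The times of all openings, and all values $r_u$ and $z_u$, are determined by $\sigma$. Hence $\tau$ is independent of the coins of $B$.

The *virtual history* consists of $\tau$ and the coins of $B$. It determines the pools, the lists of $B$, and $\Phi$. Conditioned on it, the mentors of different real items evolve independently, and each is uniform in the pool of its node. Thus $\ell(v)$ is the conditional expected number of real items with mentor $v$.

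Put $\Lambda=Mn/F$. We have
$$n_i\le gN_i,\qquad gN=n(1+3/F)^M\le2n,\qquad gF\le\Lambda,\qquad|\tau|\le MN .$$

**Observation C.1.** Let $u$ be an opened node, and let $z'_u$ be the vacancy of its most recently opened child, or 0 if there is none. Then
$$r_u+z_u+2z'_u\le g|P_u| .$$
In particular, all loads are at most $g$. Moreover $\sum_uz_u\le\Lambda$, so the coefficient of each load in $\Phi$ lies in $[0,2\Lambda]$.

*Proof.* For a leaf, $r_u+z_u=n_M=g|P_u|$. Now let $u$ have depth $i<M$ and $k$ opened children. Exactly $kn_{i+1}-z'_u$ items have left $u$, so $r_u+z_u=(F-k)n_{i+1}+z'_u$. Therefore
$$r_u+z_u+2z'_u\le(F+3-k)n_{i+1}\le g(F+3-k)N_{i+1}=g|P_u| .$$
Each node has at most one opened child with positive vacancy. Hence $\sum_uz_u\le\sum_{i<M}F^in_{i+1}=\Lambda$. ∎

**Lemma C.2.** Suppose that the mentor of $x$ is uniform in $S$ and is redrawn into $S'$. Suppose that the other mentors are independent of it, and that the expected number of them equal to $v$ is at most $\ell(v)\le g$. Then, in expectation:

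1. The old position of $x$ is at most $\sum_v\ell(v)G_S(v)+g+1$.
2. The distance that $x$ moves backward is at most $\sum_v\ell(v)(G_{S'}(v)-G_S(v))^++g$.
3. The distance that $x$ moves forward is at most $\sum_v\ell(v)(G_S(v)-G_{S'}(v))^++g$.

*Proof.* The number $\xi$ used in the redraw is uniform in $(0,1]$. The old mentor is behind $v$ exactly when $\xi>1-G_S(v)$. The new mentor is behind $v$ exactly when $\xi>1-G_{S'}(v)$.

An item that precedes $x$ either shares its mentor or has an earlier one. This gives part 1. Suppose that $x$ moves backward past an item with mentor $v$. Then either $v$ is the new mentor, or the new mentor is behind $v$ and the old one is not. This gives part 2, and part 3 is symmetric. ∎

After the initial sorting, a run consists of five types of **events**:

1. $B$ makes a paid swap.
2. $B$ makes a free move.
3. A prepaid vacancy grows and $B$ accesses an item.
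4. A new pool is drawn, in step 1 of Open.
5. A real request is served.

The *amortized cost* of an event is its cost in the real list plus the change in $\Phi$.

**Lemma C.3.** Given the virtual history, the expected amortized cost is at most $g^2$ for an event of type 1, and at most 0 for an event of type 2.

*Proof.* Suppose that $B$ swaps $v$ and $w$. By independence, the expected real cost is at most $\ell(v)\ell(w)$. If $v\in P_u$, put $\omega(v)=(z_u+2z'_u)/|P_u|$, and define $\omega(w)$ in the same way.

The swap changes $G_u(w)$ by $1/|P_u|$. This value occurs in the term of $u$, with Lipschitz constant $\ell(w)z_u$. It also occurs in the term of the last opened child of $u$, with Lipschitz constant at most $2\ell(w)z'_u$. The symmetric statement holds with $v$ and $w$ exchanged, and nothing else changes. By Observation C.1, the expected amortized cost is at most
$$\ell(v)\ell(w)+\ell(w)\omega(v)+\ell(v)\omega(w)\le(\ell(v)+\omega(v))(\ell(w)+\omega(w))\le g^2 .$$

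A free move concerns an item $v$ in the pool of the node $u'$ that is being opened. No real item has entered $u'$, so $\ell(v)=0$ and the real list does not change. For $w\ne v$, only $G_{u'}(w)$ can change, and it decreases. The node $u'$ has no opened child, and $\theta$ is nondecreasing in the standard model. Hence $\Phi$ does not increase. ∎

**Lemma C.4.** The expected amortized cost of an event of type 3 is at most $g^2$ times the expected cost of $B$'s access.

*Proof.* Suppose that a child $u'$ of $u$ is being opened. The real list pays nothing. The potential grows by at most $g\sum_v\ell(v)G_u(v)\le g^2\sum_vG_u(v)$. This is at most $g^2$ times the mean position of $P_u$ in $B$'s list.

Condition on the coins of $B$ and on all earlier virtual requests. This fixes $B$'s list. Let $W$ be the pool that $u$ had before this opening, minus the items already requested in this opening. The next request is uniform in $W$, and $P_u$ is a uniform subset of $W$ of fixed size. So the expected access cost and the expected mean position of $P_u$ both equal the mean position of $W$. ∎

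**Lemma C.5.** An event of type 4 that draws a pool $S$ has expected amortized cost $O(g|S|\Lambda)$.

*Proof.* Let $W$ be the old pool of the parent $u$, and let $W'=W\setminus S$. Put $\Delta=\sum_v|G_S(v)-G_W(v)|$.

For each $v$, the value $G_S(v)$ is the mean of $|S|\ge F^2$ indicators sampled without replacement. It has expectation $G_W(v)$ and variance at most $1/(4F^2)$. Hence $g\,\mathbb E[\Delta]\le gN/(2F)\le\Lambda$. We also have $|S|\le|W'|$ and
$$G_{W'}-G_W=\frac{|S|}{|W'|}(G_W-G_S).$$
There are three contributions.

*Changing the loads.* The loads change by a total of $2r_u|S|/|W|\le2g|S|$ in absolute value. This increases $\Phi$ by at most $4g|S|\Lambda$.

*Replacing $W$ by $W'$.* During the redraws, each expected load lies between its old and new values, so it is at most $g$. By Lemma C.2, each of the $r_u$ redraws costs at most $g\Delta|S|/|W'|+2g$ in expectation. The term of $u$ in $\Phi$ grows by at most $z_ug\Delta|S|/|W'|$. The terms of its earlier children are zero. We have $r_u+z_u\le g|W'|$ and $r_u\le Fg|S|$. The total is therefore at most $g^2|S|\Delta+2g|S|\Lambda$.

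*Adding the new term.* The new node has prepaid vacancy 0 and vacancy at most $g|S|$. Since $|G_S-G_{W'}|\le2|G_S-G_W|$, its term is at most $2g^2|S|\Delta$.

Taking expectations completes the proof. ∎

**Lemma C.6.** Given the virtual history, an event of type 5 has expected amortized cost $O(\Lambda)$.

*Proof.* Suppose that $x$ passes from $u$ to $u'$. By Lemma C.2, in either model its access and move have expected cost at most
$$\sum_v\ell(v)\big[G_u(v)+\theta(G_{u'}(v)-G_u(v))\big]+4g .$$
Both $z_{u'}$ and $\bar z_{u'}$ decrease by 1, which lowers $\Phi$ by exactly the displayed sum over $v$. The loads then change by a total of 2, which raises $\Phi$ by at most $4\Lambda$. ∎

**Corollary C.7.** The expected real cost of the segment is at most $g^2\,\mathbb E[B(\tau)]+O(n^2)$.

*Proof.* The initial sorting costs at most $n^2$. The potential starts at 0 and is nonnegative. The drawn pools have total size at most $MN$, and there are at most $Mn$ real requests. So the errors in Lemmas C.5 and C.6 sum to $O(Mn\Lambda)=O(M^2n^2/F)=O(n^2)$. ∎

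We next show that the virtual instance is not harder than the real one.

**Lemma C.8.** For every outcome of $\tau$, we have $g^2\,OPT(\tau)\le OPT(\sigma)+O(n^2)$.

*Proof.* Cut $\sigma$ into $J=H^3$ blocks of at most $Hn/J$ requests. Let $\lambda_1,\dots,\lambda_J$ be the lists of Corollary B.2. Their cost is $OPT(\sigma)+O(n^2)$.

Assign each opening, together with its virtual requests, to the block of the next real request. If there is no such request, assign it to block $J$. Call an opened non-root node *clean* if its vacancy reaches 0 and all entries into it occur in the block of its opening.

A node has at most $J$ opened children that are not clean. Indeed, at most one of them is never filled. Each of the others is filled in a later block than the one in which it was opened, and the next child is opened only after that. The number of virtual requests made in openings of nodes that are not clean is thus at most
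$$\sum_{i<M}F^iJN_{i+1}\le MJN/F .$$

Now complete the tree from the top down, without issuing requests. At a node of depth $i$, give each unopened child $N_{i+1}$ items from the pool. Distribute the real items that remain at the node so as to fill all vacancies of its children.

Every leaf ends with $gF^2$ real items and $F^2$ virtual items. Split these real items into $F^2$ groups of size $g$, and match the groups with the virtual items of the leaf. Call the virtual items that reach no leaf *spare*. There are $N-F^{M+2}\le3MN/F$ of them, and each is requested at most $M$ times.

Apply Lemma B.3. Serve the virtual requests of block $j$ with the list $\tilde\lambda_j$, followed by the spare items in a fixed order. We bound $g^2$ times the expected cost of this solution.

*Swaps.* Reaching the first list contributes at most $g^2N^2=O(n^2)$. The remaining swaps contribute at most $\sum_jd(\lambda_{j-1},\lambda_j)$.

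*Requests to spare items, or in openings of nodes that are not clean.* There are at most $(3M^2+MJ)N/F=O(N)$ of these. They contribute $O(g^2N^2)=O(n^2)$.

*The other requests.* Consider a request to $v$ made in block $j$, in the opening of a clean node $u$. It contributes at most $g^2+\sum_x\lambda_j(x)$, where $x$ ranges over the group of $v$. That group lies in a leaf of the subtree of $u$. Since $u$ is clean, each such $x$ entered $u$ through a real request in block $j$. We charge $\lambda_j(x)$ to that request. A real request determines both $u$ and $v$, so it is charged at most once. The terms $g^2$ sum to at most $g^2MN=O(n^2)$. ∎

*Proof of Theorem 5.1.* Since $\tau$ is independent of the coins of $B$, we have $\mathbb E[B(\tau)]\le c\,\mathbb E[OPT(\tau)]+O(N^2)$. By Corollary C.7 and Lemma C.8, the expected cost of a truncated segment is at most $c$ times its optimum, plus $O(n^2)$. Lemma 2.1 adds $O(n^2)$.

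At most $m/(Hn)+1$ segments are started. Their optima, each taken from the initial list, sum to at most the overall optimum plus $n^2$ per segment. Summing over the segments proves the theorem. ∎

*Proof of Lemma 5.2.* We may assume that an algorithm passes between lists with as few paid swaps as possible. There are then finitely many deterministic strategies for $CN^2$ requests. Minimizing $c$ over their mixtures is a linear program with integer data. This gives $\gamma$ and an optimal mixture.

Suppose that $c_N<\gamma$. Choose $c$ with $c_N<c<\min(\gamma,5)$, and let $A$ be $c$-competitive. We build an input piece by piece. Given the previous pieces, consider the algorithm that simulates $A$ on them, moves to the resulting list, and continues as $A$. Since $c<\gamma$, there is a piece $\tau$ on which this algorithm has expected cost more than $c\,OPT(\tau)+4N^2$.

On this piece, $A$ pays more than $c\,OPT(\tau)+3.5N^2$ in expectation. The optimum for the concatenation is at most the sum of the optima of the pieces, plus $N^2/2$ per piece. After $k$ pieces, the expected cost of $A$ therefore exceeds $c\cdot OPT$ by at least $kN^2$. This contradicts competitiveness, so $\gamma\le c_N\le4$.

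Finally, let $B$ run the optimal mixture on consecutive pieces of $CN^2$ requests, returning to the initial list between pieces. Then
$$\mathbb E[B(\tau)]\le\gamma\,OPT(\tau)+O(N^2)\Big(\frac{|\tau|}{CN^2}+1\Big).$$
The claim follows from $|\tau|\le OPT(\tau)$. ∎

*Proof of Theorem 1.2.* Take $H=2^{C^2}$, take $N$ as in Section 5, and take $B$ from Lemma 5.2. Run Algorithm 1 with uniformly random $a$ and $R$. If $b_i\le N$, let $A_i$ be $B$ with padding. This case includes $i=0$. Otherwise let $A_i$ be Algorithm 3.

For fixed $a$, the instances $\sigma^i$ are determined by $\sigma$. Theorem 5.1 gives
$$\mathbb E\sum_iA_i(\sigma^i)\le(\gamma+O(1/C))\sum_iOPT(\sigma^i)+O(\Gamma)+\alpha,$$
where $\alpha=O\big(\sum_i(b_i^2+N^2)\big)$ does not depend on $\sigma$. By Theorem 3.4, the combined algorithm is $(\gamma+\kappa/C)$-competitive for every $n$, where $\kappa$ is an absolute constant. Hence
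$$\gamma\le c_N\le c^*\le\gamma+\kappa/C .$$
Take $C=\max(2,\lceil\kappa/\varepsilon\rceil)$. Then $N=2^{O(H^2\log H)}=2^{2^{O(1/\varepsilon^2)}}$. The algorithm $B$ is a finite table that depends only on $\varepsilon$, and all other steps take time $f(\varepsilon)\cdot\mathrm{poly}(n)$ per request. ∎

## Appendix D. Hardness for Time Windows

In the model of [9], all swaps are paid, and an access to a prefix costs its length. In Minimum Latency Set Cover we are given nonempty subsets $S_1,\dots,S_r$ of a set of $k$ elements. We seek an ordering of the elements that minimizes the sum, over $j$, of the position of the last element of $S_j$. Let $L\ge1$ be the optimum.

*Proof of Theorem 1.3.* Let $s=\lceil2/\varepsilon\rceil$. Replace each element by $g=sr^2$ copies. The input has $K=sgk^2$ rounds, each with $r$ time steps. At step $j$ of a round, all copies of the elements of $S_j$ are requested. Their window consists of that time step alone.

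Arranging the copies once, according to an optimal ordering, gives a solution of cost at most
$$(gk)^2+KgL=Kg(L+1/s).$$
An $\alpha$-approximate solution therefore has a round of cost at most $\alpha g(L+1/s)$. Let $D$ be the number of swaps in this round, and let $\lambda$ be the list given by Lemma B.1. Order the elements by the positions of their last copies in $\lambda$, and let $L'$ be the value of this ordering.

Suppose that the last element of $S_j$ has position $p$ in this ordering. Its last copy then has position at least $gp$ in $\lambda$. By Lemma B.1, serving that copy at step $j$ costs at least $gp-\sqrt{2D}$. The round thus costs at least
$$D+gL'-r\sqrt{2D}\ \ge\ gL'-r^2/2\ \ge\ g(L'-1/s).$$
It follows that $L'\le\alpha(L+1/s)+1/s\le(1+\varepsilon)\alpha L$. ∎
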